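\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sfX}{\mathsf{X}}
\newcommand{\sfY}{\mathsf{Y}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\T}{\mathrm{T}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dCrit}{\mathrm{dCrit}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Kos}{\mathrm{Kos}}
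\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\hO}{\widehat{\cO}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Batalin--Vilkovisky quantization and Hodge degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that on a proper oriented $(-1)$-shifted symplectic Deligne--Mumford stack the coherent cohomology of half-densities is isomorphic to the cohomology of the perverse sheaf of vanishing cycles. So the Batalin--Vilkovisky spectral sequence, which leads from the B twist of supersymmetric mechanics to the A twist, degenerates. The proof constructs a filtration on half-densities whose associated graded is the graded de Rham complex of the Donaldson--Thomas mixed Hodge module. Applications include a Kodaira vanishing theorem and a formula for the Ext groups between oriented algebraic Lagrangians with an arbitrarily singular compact intersection.
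\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{The two twists}

Let $M$ be a K\"ahler manifold and $\beta$ a closed holomorphic one-form. The main theorem of Safronov and Williams \cite[Theorem 2.22]{SW} says that the family of supercharges joining the B twist of supersymmetric mechanics into $(M,\beta)$ to the A twist is a Batalin--Vilkovisky (BV) quantization of the derived zero locus of $\beta$.

In their applications $M$ is infinite-dimensional, and one keeps only the zero locus. This is a $(-1)$-shifted symplectic stack $\sfX$ \cite{PTVV} with an orientation, that is, a square root $\cL$ of $\det(\bL_\sfX)$. Put $X=t_0(\sfX)$ and let $P_\sfX$ be the perverse sheaf of \cite{BBDJS,BBBJ}. The spaces of states are then taken to be
\[\text{B twist: }\ \rH^\bullet(\sfX,\cL),\qquad\qquad \text{A twist, for generic parameters: }\ \rH^\bullet(X,P_\sfX).\]
According to \cite[Conjecture 1.18]{SW} a BV quantization deforms the first space to the second. Gunningham and Safronov \cite{GS} proved a version of this for Lagrangian intersections. Pridham \cite{Pri25} proved that on a Deligne--Mumford stack the canonical quantization, constructed in \cite{Pri19,Pri25}, recovers $P_\sfX$ once $\hbar$ is inverted.

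\subsection*{Degeneration}

For proper $X$ these results give a spectral sequence, and hence an inequality $\dim\rH^i(\sfX,\cL)\geq\dim\rH^i(X,P_\sfX)$. If $\sfX=\T^*[-1]M$ with $M$ smooth and projective, equality is the degeneration of the Hodge--de Rham spectral sequence. If $\sfX$ is globally the critical locus of a function on a smooth quasi-projective variety, equality is the Barannikov--Kontsevich theorem (see \cite{Sab,OV}), which Mochizuki \cite{Moc} has extended to K\"ahler manifolds. Mladenov \cite{Mla20,Mla26} proved degeneration for clean intersections of compact K\"ahler Lagrangians. We show that in the algebraic setting neither a global potential nor any smoothness is needed.

\begin{mainthm}\label{thm:A}
Let $(\sfX,\cL)$ be an oriented $(-1)$-shifted symplectic derived Deligne--Mumford stack over $\C$ such that $X$ is proper. Then for every $i$
\[\dim\rH^i(\sfX,\cL)=\dim\rH^i(X,P_\sfX).\]
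More precisely, $\rH^i(\sfX,\cL)$ has a finite filtration whose associated graded is the associated graded of the Hodge filtration on $\rH^i(X,P_\sfX)$.
\end{mainthm}

For projective schemes the equality of Euler characteristics follows from virtual Riemann--Roch \cite{FG} and Behrend's theorem \cite{Beh}, so Theorem \ref{thm:A} refines Behrend's formula degree by degree. It comes with a statement about sheaves, in which properness plays no role. Let $\cP$ be the mixed Hodge module lifting $P_\sfX$ and $\iota\colon X\to\sfX$ the inclusion.

\begin{mainthm}\label{thm:B}
Let $(\sfX,\cL)$ be an oriented $(-1)$-shifted symplectic derived Deligne--Mumford stack over $\C$ such that $X$ is quasi-compact with affine diagonal. Then $\cL$ has a finite filtration in the derived category of $\cO_\sfX$-modules with associated graded $\bigoplus_p\iota_*\gr^F_p\DR(\cP)$.
\end{mainthm}

\subsection*{Unfoldings}

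On a single Darboux chart the quantization is a twisted de Rham complex, and the $V$-filtration relates it to the Hodge filtration on vanishing cycles. This local mechanism is known: see \cite{Sai94,Sab,SS,Moc}. The difficulty is gluing. A twisted de Rham complex over $\C\ps{\hbar}$ is not a perverse sheaf, so gluing such complexes involves higher homotopies, and there is no evident reason for these to respect the $V$-filtration.

We get around this by adding parameters to each chart until the total space of the critical locus is smooth. The quantization of such an unfolding is a single sheaf, and it has no nonconstant automorphisms preserving its natural operators. Deformations of affine charts are unobstructed, so the unfoldings can be chosen compatibly on all multiple overlaps. The higher gluing data of $\sfX$ is then stored in the unfoldings, and only ordinary isomorphisms of sheaves remain to be checked.

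Several ingredients are borrowed. The relation between families of $(-1)$-shifted symplectic schemes and Lagrangians in the cotangent bundle of the base is due to Park \cite{Par}. Proposition \ref{prop:hormander} is a version of H\"ormander's equivalence of phase functions \cite{Hor}. Lemma \ref{lm:rigid} is a version of the rigidity of simple deformation quantization modules \cite{DS}, with the connection in $\hbar$ used as in \cite{GS,Pri25}. The \v{C}ech construction follows Saito's treatment of filtered $D$-modules on singular spaces \cite{Sai88}.

\subsection*{Examples}

\begin{itemize}
\item \textbf{BV quantization}. For proper $X$ the cohomology of Pridham's quantization is free over $\C\ps{\hbar}$. For projective schemes this remains true after twisting by a unitary local system, such as the one which appears in \cite[Proposal 2.23]{SW}.
\item \textbf{Lagrangian intersections}. For oriented algebraic Lagrangians $L_0,L_1$ with compact intersection, the groups $\Ext^\bullet(K_{L_0}^{1/2},K_{L_1}^{1/2})$ are given by the cohomology of the perverse sheaf. The intersection may be singular and nonreduced.
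\item \textbf{Donaldson--Thomas theory}. Categorified invariants of a proper moduli space are coherent cohomology groups. On a projective moduli space half-densities satisfy Kodaira vanishing.
\item \textbf{Artin stacks}. Both Theorem \ref{thm:A} and \cite[Conjecture 1.18]{SW}, as stated there, fail for $\T^*[-1]\mathrm{B}\mathbf{G}_m$. We do not prove a modified statement for Artin stacks.
\end{itemize}

\subsection*{Organization of the paper}

Section \ref{sect:background} collects what we need about Darboux charts and Hodge modules. Section \ref{sect:unfoldings} constructs a compatible system of unfoldings, and Section \ref{sect:quantization} quantizes a single one. The two theorems are proved in Section \ref{sect:degeneration}. Section \ref{sect:examples} contains the applications and the counterexamples.

\section{Shifted symplectic stacks and vanishing cycles}
\label{sect:background}

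Until the end of Section \ref{sect:degeneration} we fix $(\sfX,\cL)$ as in Theorem \ref{thm:B}. Perverse sheaves have complex coefficients and live in the analytic topology. All other sheaves live on the small \'etale site. For an \'etale map $Y\to X$ we write $\sfY\to\sfX$ for its derived enhancement.

\subsection{Darboux charts}

For a derived scheme $\sfY$ over a ring $R$ put
\[\Ex(\sfY/R)=\R\Gamma\bigl(\sfY,\mathrm{fib}(\d\colon\cO_\sfY\to\bL_{\sfY/R})\bigr).\]
This is the de Rham complex modulo the second step of the Hodge filtration. A \defterm{primitive} is a point of the space of degree $0$ cocycles of $\Ex(\sfY/R)$. Its de Rham differential is a closed two-form of degree $-1$.

\begin{example}\label{ex:dcrit}
Let $U$ be smooth and affine with \'etale coordinates $x_1,\dots,x_N$, and let $f\in\cO(U)$. Then $\dCrit(f)$ is the spectrum of the Koszul algebra $\cO(U)[y_1,\dots,y_N]$, with $|y_i|=-1$ and $\delta y_i=\partial_if$. It has the primitive $\theta_f=(f,\sum y_i\d x_i)$, and $\det(\bL_{\dCrit(f)})$ is the pullback of $K_U^{\otimes2}$. The same formulas apply over a base.
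\end{example}

By the Darboux theorem \cite[Theorem 5.18]{BBJ}, $\sfX$ is \'etale locally symplectomorphic to some $\dCrit(f)$, where $f$ vanishes at its critical points. The symplectic form of $\sfX$ has a unique primitive $\theta$ whose underlying function is nilpotent \cite[Proposition 3.2]{KPS}. Indeed, de Rham cohomology vanishes in negative degrees, so the local primitives form a torsor over the constant sheaf $\C$, and nilpotence fixes the constant.

\begin{defn}
Let $Y\to X$ be \'etale with $Y$ affine. A \defterm{chart} on $Y$ consists of
\begin{itemize}
\item a pair $(U,f)$ as in Example \ref{ex:dcrit}, such that $f$ vanishes at its critical points and is nowhere locally constant,
\item an equivalence $(\sfY,\theta)\simeq(\dCrit(f),\theta_f)$,
\item an isomorphism $\cL|_\sfY\cong K_U|_\sfY$ of square roots of $\det(\bL_\sfY)$.
\end{itemize}
We write $I\subset\cO_U$ for the ideal of $Y_{\mathrm{red}}$ and $\widehat U=(Y,\hO)$ for the $I$-adic completion of $U$.
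\end{defn}

Adding the square of a new variable to $f$ does not change $(\dCrit(f),\theta_f)$, and two square roots are \'etale locally isomorphic. So we may fix an affine \'etale cover $X_0\to X$ with a chart of constant even dimension $N$. \emph{All charts below have this dimension.} An affine \'etale map $Y'\to Y$ extends to an affine \'etale map $U'\to U$, so charts can be restricted. In particular, every term $X_n$ of the \v{C}ech nerve of $X_0\to X$ is affine and has a chart.

\subsection{The perverse sheaf}
\label{sect:perverse}

We use the following property of $P_\sfX$, which is contained in \cite[Theorem 6.9]{BBDJS} and \cite[Section 4]{BBBJ}. A chart identifies $P_\sfX|_Y$ with the perverse sheaf $\varphi_f$ of vanishing cycles of $\C_U[N]$. Suppose $(U,f)$ and $(U',f')$ are charts on $Y$, and $\Psi\colon U\to U'$ is \'etale, restricts to the identity of $Y$ and satisfies $f'\circ\Psi=f$. Then $\det(\d\Psi)$ defines an automorphism of the square root $\cL|_{Y_{\mathrm{red}}}$, which is a locally constant sign $\varepsilon(\Psi)$. The composite $\varphi_{f'}\cong P_\sfX|_Y\cong\varphi_f$ equals $\varepsilon(\Psi)\Psi^*$.

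These maps are isomorphisms of mixed Hodge modules, so $P_\sfX$ underlies a mixed Hodge module $\cP$ on $X$, meaning one on $X_0$ with a descent datum. Up to a Tate twist it is the one defined in \cite{BBDJS}.

\subsection{Filtered de Rham complexes}
\label{sect:DR}

Let $\cN$ be a mixed Hodge module on an affine scheme $Y$, and let $w\colon Y\to\bA^m$ be unramified. Embed $Y$ as a closed subscheme of a smooth affine $U$ and extend $w$ to $U$. Let $(\cN_U,\nabla)$ be the Rees module, with its $\hbar$-connection, of the filtered left $D_U$-module underlying $\cN$. The \defterm{transfer complex} is
\[\Tr(\cN,w)=\bigl(\Omega^\bullet_U\otimes\cN_U[\eta_1,\dots,\eta_m],\ \nabla+\eta\cdot\d w\wedge(-)\bigr)[\dim U].\]
If $z_j$ are the coordinates of $\bA^m$, the Rees algebra of $D_{\bA^m}$ acts by $-\hbar\partial_{z_j}=\eta_j$ and $z_j=w_j+\hbar\partial_{\eta_j}$. We index Hodge filtrations as for right $D$-modules.

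\'Etale locally $w$ is a closed embedding, and $\Tr(\cN,w)$ computes the filtered direct image along it. So it is a left resolution of a graded sheaf $\cN^w$ on $Y$ without $\hbar$-torsion. Its terms have no higher cohomology on affine schemes, so it remains a resolution after taking sections over them.

For a $\C[\eta]$-module $M$ let $\Kos(M)=M[\epsilon_1,\dots,\epsilon_m]$ be the Koszul complex, with $|\epsilon_j|=-1$ and $\delta\epsilon_j=\eta_j$. There are quasi-isomorphisms
\begin{equation}\label{eq:kos}
\Kos(\cN^w)\longleftarrow\Kos(\Tr(\cN,w))\longrightarrow\Tr(\cN,w)/(\eta),
\end{equation}
and the last term is the Rees complex of the filtered de Rham complex of $\cN$ on $U$. We note two consequences.
\begin{itemize}
\item The module $\cN^w$ is independent of the choices. By the Riemann--Hilbert correspondence, the canonical isomorphism between two models is the unique one which induces, through \eqref{eq:kos}, the identity of the underlying perverse sheaf. For two extensions $w,w'$ to the same $U$ it is given by
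\begin{equation}\label{eq:exp}
\exp\bigl(\eta\cdot(w'-w)/\hbar\bigr)\colon\Tr(\cN,w')\longrightarrow\Tr(\cN,w),
\end{equation}
since this map commutes with the differentials and with $\eta_j,z_j$, and is the identity modulo $\eta$.
\item If $w=(w_1,w_2)$ with $w_1$ unramified, setting the second group of variables $\eta,\epsilon$ to zero gives a quasi-isomorphism $\Kos(\cN^w)\to\Kos(\cN^{w_1})$.
\end{itemize}

Now let $\cN$ be a mixed Hodge module on $X$. Fix a closed embedding $w\colon U\to\bA^m$ of the chart of $X_0$. The maps $w_n=(w\circ\mathrm{pr}_0,\dots,w\circ\mathrm{pr}_n)\colon X_n\to(\bA^m)^{n+1}$ are unramified. Each injection $[k]\to[n]$ gives a quasi-isomorphism $\Kos(\cN^{w_n})\to\Kos(\cN^{w_k})|_{X_n}$, compatibly with composition. By \'etale descent for derived $\infty$-categories this diagram defines a graded complex $\DR_\hbar(\cN)$ of $\C[\hbar]$-modules on $X$. We denote its graded pieces by $F_p\DR(\cN)$. Its reduction modulo $\hbar$ is the complex of $\cO_X$-modules $\bigoplus_p\gr^F_p\DR(\cN)$. Since the Hodge filtration is good, all but finitely many summands are acyclic.

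Two choices $(X_0,w)$ and $(X'_0,w')$ are compared by means of the maps $(w_n,w'_k)$ on $X_n\times_XX'_k$. The same comparison shows that $\DR_\hbar$ commutes with finite direct images. For a Zariski cover of a scheme we recover Saito's \v{C}ech construction \cite[Section 2]{Sai88}. By regularity, $\DR_\hbar(\cN)$ computes at $\hbar=1$ the cohomology of the underlying perverse sheaf.

\begin{prop}\label{prop:strict}
If $X$ is proper, then $\rH^i(X,\DR_\hbar(\cN))$ is a free $\C[\hbar]$-module of finite rank.
\end{prop}
\begin{proof}
We have to show that the Hodge filtration on $\R\Gamma(X,\DR(\cN))$ is strict. For a proper scheme and a pure $\cN$, Saito's direct image theorem says that this is a pure Hodge complex (\cite[Th\'eor\`eme 5.3.1]{Sai88}, \cite[Theorem 2.14 and Section 4]{Sai90}).

Suppose $X$ is a stack and $\cN$ is pure with strict support $S$. By \cite[Th\'eor\`eme 16.6]{LMB} there is a finite surjective generically \'etale map $\pi\colon Z\to S$ from an integral scheme, which is then proper. Generically $\cN$ is a variation of Hodge structure. Its pullback to a small dense open subset of $Z$ is polarizable after a finite \'etale cover, hence polarizable. So it extends to a pure Hodge module $\cN'$ with strict support $Z$ \cite[Theorem 3.21]{Sai90}. The module $\pi_*\cN'$ has strict support $S$. It contains $\cN$ as a direct summand generically, and therefore globally. Hence $\R\Gamma(X,\DR(\cN))$ is a summand of a pure Hodge complex.

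In general the weight filtration of $\cN$ now makes $\R\Gamma(X,\DR(\cN))$ a mixed Hodge complex. The Hodge filtration of such a complex is strict \cite[Scholie 8.1.9]{Del}.
\end{proof}

\subsection{The microlocal $V$-filtration}
\label{sect:V}

Fix a chart $(U,f)$. Let $B=\cO_U[\partial_t]$ be the direct image of $\cO_U$ under the graph embedding of $f$. It has the Hodge filtration $F_pB=\bigoplus_{i\leq p}\cO_U\partial_t^i$ and the decreasing Kashiwara--Malgrange filtration $V$, indexed by $\frac1e\Z$ for some $e$, such that $\partial_tt-\alpha$ is nilpotent on $\gr_V^\alpha$. The filtered $D$-module underlying $\cP|_Y$ is $\bigoplus_{0\leq a<1}\gr^a_VB$, up to a fixed shift of $F$ on each summand. We have $F_0B\subset V^{>0}B$, the filtration $F$ is good on each $\gr_V^aB$, and $tF_pV^aB=F_pV^{a+1}B$ for $a>0$ \cite[Section 3.2]{Sai88}.

Put $\hbar=-\partial_t^{-1}$ and $G=\cO_U[\hbar]\subset\widetilde B=\cO_U[\hbar^{\pm1}]$. The operators $\hbar\partial_{x_i}$ and $\hbar\partial_tt$ of the $D$-module $\widetilde B$ act on $G$ by
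\[\nabla_i=\hbar\partial_i+\partial_if,\qquad T_f=\hbar^2\partial_\hbar-f.\]
Saito's microlocal $V$-filtration \cite[Section 2]{Sai94} on $\widetilde B$ is a filtration by $D_U[\partial_tt]$-modules. It satisfies $V^\alpha\widetilde B=V^\alpha B\oplus\hbar G$ for $\alpha\leq1$, and $\hbar V^\alpha\widetilde B=V^{\alpha+1}\widetilde B$ for all $\alpha$. Give $G$ the induced filtration. Then $G=V^0G$, the operators $\hbar,\nabla_i,T_f$ raise $V$ by one, and
\begin{equation}\label{eq:grG}
\gr_V^{a+p}G=\hbar^pF_p\gr_V^aB\qquad(0\leq a<1,\ p\in\Z).
\end{equation}
Thus $\gr_VG$ is the Rees module $\cP_U$. From now on we grade $\cP_U$, and the objects built from it, in this way. On $\gr_V^\alpha G$ we have $T_f=\hbar(\alpha+\nu)$, where $\nu$ is a nilpotent endomorphism of the $D$-module underlying $\cP$. All of this commutes with \'etale base change.

\begin{lm}\label{lm:topology}
The filtration $V$ defines the $(I,\hbar)$-adic topology on $G$. In particular, the completion of $G$ is $\widehat G=\hO\ps{\hbar}$.
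\end{lm}
\begin{proof}
The quotient $G/V^\alpha G$ is killed by a power of $\hbar$. By \eqref{eq:grG} it is coherent and supported on $Y$, so it is also killed by a power of $I$.

For the converse consider the coherent sheaf
\[F_{p+1}V^1B\Big/\Bigl(F_pV^1B+\sum_i\partial_{x_i}F_pV^1B+\partial_tt\,F_pV^1B\Bigr)\]
on $U\times\bA^1$, where $p\geq0$. It vanishes where $t\neq0$, because $V^1B=B$ there. For large $p$ it vanishes modulo $t$, because $tF_{p+1}V^1B=F_{p+1}V^2B$ and $F$ is good on the $D_U$-module $V^1B/V^2B$. So it is zero for $p\geq p_0$. Since $V^{p+1}G=\hbar^pF_pV^1B+\hbar^{p+1}G$, we obtain
\[V^{p+2}G\subset\hbar V^{p+1}G+\sum_i\nabla_iV^{p+1}G+T_fV^{p+1}G\qquad(p\geq p_0).\]
Let $G_k=\sum_{i+2j\geq k}I^i\hbar^j$. As $f$ and $\partial_if$ lie in $I$, each of $\hbar,\nabla_i,T_f$ maps $G_k$ to $G_{k+1}$. Hence $V^{p_0+1+k}G\subset G_k$ for all $k\geq 0$.
\end{proof}

\section{Unfoldings}
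\label{sect:unfoldings}

The aim of this section is to deform all the $\sfX_n$ compatibly, in such a way that the total spaces are smooth.

\subsection{Deformations}

Let $Y\to X$ be \'etale with $Y$ affine, and let $(R,\fm)$ be an Artinian local $\C$-algebra with residue field $\C$. Let $\Def(Y,R)$ be the space of affine derived $R$-schemes equipped with a primitive over $R$ and an identification of the closed fiber with $(\sfY,\theta)$. It is covariant in $R$ and contravariant for \'etale maps in $Y$, and $\Def(Y,\C)$ is a point. For surjections $R_1\to R_0\leftarrow R_2$ we have
\begin{equation}\label{eq:cohesive}
\Def(Y,R_1\times_{R_0}R_2)\simeq\Def(Y,R_1)\times_{\Def(Y,R_0)}\Def(Y,R_2).
\end{equation}
For the underlying derived schemes this is Milnor patching \cite[Theorem 16.2.0.2]{Lur}. For the primitives it holds because $\Ex$ commutes with base change in $R$. For a complete local ring $R$ put $\Def(Y,R)=\lim_k\Def(Y,R/\fm^k)$.

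Given a chart $(U,f)$, every lift $W\in\cO(U)\widehat\otimes R$ of $f$ defines a point $\xi_W\in\Def(Y,R)$. It is the relative derived critical locus of $W$ with the primitive $\theta_W$.

\begin{lm}\label{lm:versal}
Suppose $Y$ has a chart $(U,f)$ and $R$ is a nonzero quotient of $\C\ps{\eta_1,\dots,\eta_m}$. Then every point of $\Def(Y,R)$ is equivalent to some $\xi_W$. In particular, it lifts to $\Def(Y,\C\ps{\eta})$.
\end{lm}
\begin{proof}
Let $R'\to R''$ be a surjection of Artinian rings whose kernel $\fa$ is killed by the maximal ideal. Suppose $\xi'\in\Def(Y,R')$ is given with an equivalence $\xi'|_{R''}\simeq\xi_W$. By induction on $k$ it is enough to extend this to an equivalence $\xi'\simeq\xi_{W'}$ for some lift $W'$ of $W$.

The lifts of the underlying derived scheme form, up to equivalence, a torsor over $\rH^1(\sfY,\bL_\sfY^\vee)\otimes\fa$. This group is a quotient of $\cO(U)^N\otimes\fa$, which acts by changing the elements $\delta y_i$. So $\xi'$ has a model $\cO(U)\otimes R'[y]$, where $\delta y_i=g_i$ lifts $\partial_iW$.

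The map between the resulting models of $\Ex$ is surjective. Hence the primitive of $\xi'$ is represented by a cocycle
\[\Bigl(W',\ \sum y_i\alpha_i+\sum k_i\d y_i\Bigr),\qquad\alpha_i\in\Omega^1(U)\otimes R',\quad k_i\in\cO(U)\otimes\fa,\]
which lifts $\theta_W$. Changing it by the coboundary of $\pm\sum k_iy_i$, we may assume $k_i=0$. The cocycle condition is then $\d_xW'=\sum g_i\alpha_i$. The $\alpha_i$ lift the $\d x_i$, so they form a basis. Define new generators $y'_j$ by $\sum y_i\alpha_i=\sum y'_j\d x_j$. They lift the $y_j$ and satisfy $\delta y'_j=\partial_jW'$, and in terms of them the primitive is $\theta_{W'}$.
\end{proof}

\subsection{Equivalences of unfoldings}

Now let $R=\C\ps{\eta_1,\dots,\eta_m}$ and $\widehat U_R=(Y,\hO\ps{\eta})$. Write $W=f+\eta\cdot w+O(\eta^2)$. Let $\fJ\subset\hO\ps{\eta}$ be the ideal generated by $\partial_1W,\dots,\partial_NW$, and let $\Lambda_W\subset\widehat U_R$ be the formal subscheme that it defines.

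\begin{defn}
The function $W$ is an \defterm{unfolding} on $Y$ if $w|_Y\colon Y\to\bA^m$ is unramified.
\end{defn}

The tangent space of $Y$ at a closed point is the kernel of the Hessian $H$ of $f$. So $W$ is an unfolding if and only if the matrix $(H,\partial_xw)$ has rank $N$ at all closed points. Equivalently, the tangent spaces of $\Lambda_W$ have dimension $m$. This depends only on $\xi_W$, since $\cO(\Lambda_W)$ is the limit of the rings $\rH^0(\cO)$ of the deformations over $R/\fm^k$. For an unfolding the $\partial_iW$ form a regular sequence, $\Lambda_W$ is regular, and the derived schemes underlying $\xi_W$ are the derived base changes of $\Lambda_W$ to $R/\fm^k$.

\begin{prop}\label{prop:hormander}
Let $W$ and $W'$ be unfoldings on $Y$, defined on charts $(U,f)$ and $(U',f')$. An equivalence $\xi_W\simeq\xi_{W'}$ induces an isomorphism $g\colon\Lambda_W\to\Lambda_{W'}$ over $R$ which is the identity on $Y$. \'Etale locally on $Y$ it extends to an isomorphism $\Phi\colon\widehat U_R\to\widehat U'_R$ over $R$ with $W'\circ\Phi=W$. Moreover, $w|_Y=w'|_Y$.
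\end{prop}
\begin{proof}
We obtain $g$ by passing to the limit over $k$, and the given equivalences of derived schemes are its base changes. Fix a closed point $o\in Y$.

\emph{Step 1.} By formal smoothness $g$ extends to a map $\Phi_1\colon\widehat U_R\to\widehat U'_R$ over $R$. Its derivative in $x$ at $o$ is injective on $\ker H=\T_oY$. Adding linear combinations of the $\partial_iW$ to the components of $\Phi_1$ changes this derivative by $cH$, for an arbitrary matrix $c$. Since $\dim U=\dim U'$, we can make the derivative invertible. After shrinking $Y$, the map $\Phi_1$ is an isomorphism.

\emph{Step 2.} We claim that $W''=W'\circ\Phi_1$ is congruent to $W$ modulo $\fJ^2$. Extend $\Phi_1^*$ to a map of Koszul algebras $\hO'\ps{\eta}[y']\to\hO\ps{\eta}[y]$ by sending each $y'_i$ to a linear combination of the $y_j$. This map represents $g$, so $\Phi_1^*\theta_{W'}-\theta_W$ is a coboundary in $\lim_k\Ex$. A cochain of degree $-1$ has the form
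\[\Bigl(\sum c_iy_i,\ \sum c_{ij}y_i\d y_j+\sum c_{ijk}y_iy_j\d x_k\Bigr).\]
In its coboundary the function is $\sum c_i\partial_iW$, and the coefficient of $\d y_j$ is $\pm c_j$ modulo $\fJ$. Neither primitive contains a term with $\d y_j$. So $c_j\in\fJ$, which proves the claim.

Write $W''=W+(\partial W)^{t}b\,(\partial W)$, where $b$ is a symmetric matrix and $\partial W$ is the column of the $\partial_iW$. Then $\partial W''\equiv(1+2Hb)\partial W$ modulo $(I,\eta)\fJ$. The entries of $\partial W$ form a basis of $\fJ/\fJ^2$, and so do those of $\partial W''$. Hence $1+2Hb$ is invertible at $o$.

\emph{Step 3.} We look for a symmetric matrix $a$ such that $\Phi_2(x)=x+a\,\partial W$ satisfies $W\circ\Phi_2=W''$. Taylor's formula gives $W(x+v)=W+v^t\partial W+v^t\Theta(v)v$, with $\Theta(v)$ symmetric and congruent to $H/2$ modulo $(v,\eta)$. So it suffices to solve
\begin{equation}\label{eq:newton}
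a+a\,\Theta(a\,\partial W)\,a=b.
\end{equation}
At $o$ this reads $a+\frac12aHa=b$. Choose a branch of $\sqrt{1+2s}$ near each eigenvalue of $Hb$, with value $1$ at $s=0$ if $0$ is an eigenvalue. Put $\rho(s)=(\sqrt{1+2s}-1)/s$. Then $\rho(Hb)$ is a polynomial in $Hb$, so $a_o=b\rho(Hb)$ is symmetric. It solves the equation at $o$, because $\rho+\frac12s\rho^2=1$.

Moreover, $1+Ha_o=\sqrt{1+2Hb}$. By the choice of branches, no two eigenvalues of this matrix, equal or not, add up to zero. So the linearization
\[\dot a\longmapsto\tfrac12\bigl(\dot a(1+Ha_o)+(1+a_oH)\dot a\bigr)\]
of \eqref{eq:newton} is invertible on symmetric matrices. Therefore \eqref{eq:newton} has a solution through $a_o$ on an \'etale neighborhood of $o$ in $Y_{\mathrm{red}}$, and by Hensel's lemma this solution lifts to $\hO\ps{\eta}$.

The map $\Phi_2$ is the identity on $\Lambda_W$, and its derivative $1+a_oH$ at $o$ is invertible. So $\Phi=\Phi_1\circ\Phi_2^{-1}$ is the required isomorphism near $o$. Differentiating $W'\circ\Phi=W$ in $\eta$ and restricting to $Y$ gives the last assertion.
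\end{proof}

Square roots of a line bundle extend uniquely over nilpotent and derived thickenings. So $\cL$ extends, functorially, to a square root of the determinant of the relative cotangent complex on every deformation. For an unfolding this is a line bundle $\cL_W$ on $\Lambda_W$, which the chart identifies with $K_U|_{\Lambda_W}$. An equivalence as above gives an isomorphism $g^*\cL_{W'}\cong\cL_W$. The Jacobian $\det(\d_x\Phi)$ is a second isomorphism between the same square roots. So the two differ by a locally constant sign, which we denote by $\varepsilon(\Phi)$.

\subsection{Unfolding the \v{C}ech nerve}

Let $w\colon U\to\bA^m$ be the embedding fixed in Section \ref{sect:DR}. Put $R_n=\C\ps{\eta^{(0)},\dots,\eta^{(n)}}$, where each $\eta^{(i)}$ is a group of $m$ variables. An increasing injection $\sigma\colon[k]\to[n]$ induces an \'etale map $X_n\to X_k$. It also induces a surjection $R_n\to R_k$ which kills the groups outside its image.

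\begin{prop}\label{prop:system}
There are unfoldings $W_n$ on $X_n$ over $R_n$, with linear terms $w_n$ on $X_n$, and equivalences
\[\xi_{W_n}|_{R_k}\simeq\xi_{W_k}|_{X_n}\quad\text{in }\Def(X_n,R_k)\]
for all $\sigma\colon[k]\to[n]$, which are coherently compatible with composition.
\end{prop}
\begin{proof}
Put $W_0=f+\eta^{(0)}\cdot w$. Suppose the system, with its coherences, has been constructed in degrees less than $n$. For $S\subset[n]$ let $R_S=R_n/(\eta^{(i)}:i\notin S)$. Restricting the system to $X_n$ gives a point of
\[\lim_{S\subsetneq[n]}\Def(X_n,R_S).\]
To extend the system to degree $n$ is to lift this point, up to a specified equivalence, to $\Def(X_n,R_n)$.

Let $\Sigma$ be a nonempty collection of subsets of $[n]$ closed under passing to subsets. Let $R_\Sigma$ be the quotient of $R_n$ by the monomials whose set of upper indices is not in $\Sigma$. Comparing monomial bases gives $R_{\Sigma\cup\Sigma'}=R_\Sigma\times_{R_{\Sigma\cap\Sigma'}}R_{\Sigma'}$, and the same holds modulo each power of the maximal ideal. By \eqref{eq:cohesive} and induction on the size of $\Sigma$ we get $\Def(X_n,R_\Sigma)\simeq\lim_{S\in\Sigma}\Def(X_n,R_S)$.

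Apply this to the collection of proper subsets. Lemma \ref{lm:versal} provides a lift, of the form $\xi_{W_n}$. Its restriction to the $i$th group of variables is equivalent to $\mathrm{pr}_i^*\xi_{W_0}$. So this restriction is an unfolding, and by Proposition \ref{prop:hormander} its linear term on $X_n$ is $w\circ\mathrm{pr}_i$. Thus $W_n$ has linear term $w_n$ and is an unfolding.
\end{proof}

\section{Quantization of an unfolding}
\label{sect:quantization}

In this section we attach a filtered sheaf to an unfolding $W$ and show that it is a functor of $\xi_W$.

\subsection{The Brieskorn module}

Consider the relative twisted de Rham complex
\[\cQ_W=\bigl(\Omega^\bullet_U\otimes\hO\ps{\eta,\hbar},\ Q=\hbar\,\d_x+\d_xW\wedge(-)\bigr)[N].\]
The differential commutes with $\eta_j$ and with the operators given on $p$-forms by
\[z_j=\hbar\partial_{\eta_j}+\partial_{\eta_j}W,\qquad T=\hbar^2\partial_\hbar-p\hbar-W+\sum_j\eta_jz_j,\]
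as one sees by conjugating formally with $e^{W/\hbar}$. We have
\[[z_i,z_j]=0,\qquad[z_i,\eta_j]=\hbar\delta_{ij},\qquad[T,\hbar]=\hbar^2,\qquad[T,\eta_j]=\hbar\eta_j.\]

\begin{defn}
The \defterm{Brieskorn module} of $W$ is the sheaf $M_W=\mathcal{H}^0(\cQ_W)$ on $Y$. It carries the quotient of the filtration
\[V^\alpha\cQ_W=\bigoplus_p\prod_\gamma\Omega^p_U\otimes V^{\alpha+p-|\gamma|}\widehat G\cdot\eta^\gamma.\]
\end{defn}

\begin{prop}\label{prop:gr}
The filtration on $M_W$ is complete, and $V^{-N}M_W=M_W$. The sheaves $V^\alpha M_W$ have no higher cohomology on affine schemes. The operators $\hbar,\eta_j,T$ raise $V$ by one, and $\hbar$ is injective on $M_W$ and on $\gr_VM_W$. We have
\[\gr_VM_W\cong\cP^w,\qquad M_W/\hbar\cong\cL_W,\]
and $T$ acts on $\gr^\alpha_VM_W$ as $\hbar(\alpha+\nu)$.
\end{prop}
\begin{proof}
By Lemma \ref{lm:topology} the filtration on $\cQ_W$ is complete. We have
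\begin{align*}
Q&=\sum_i\d x_i\wedge\nabla_i+\eta\cdot\d w\wedge(-)+O(\eta^2),\\
T&=T_f+\hbar(\eta\cdot\partial_\eta-p)+O(\eta^2).
\end{align*}
The error terms are $\hO$-linear, so they do not contribute to the associated graded. By \eqref{eq:grG} we get $\gr_V\cQ_W=\Tr(\cP,w)$, and $T$ acts on it as stated.

Over an affine scheme this complex is a resolution of $\cP^w$. By completeness $\cQ_W$ is a strict filtered resolution of $M_W$, the filtration on $M_W$ is complete, and $\gr_VM_W=\cP^w$. The terms of $V^\alpha\cQ_W$ are limits of surjective systems of coherent sheaves, which gives the vanishing of higher cohomology. As $\hbar$ is injective on $\cP^w$, it is injective on $M_W$. Finally, $M_W/\hbar=K_U\otimes\hO\ps{\eta}/\fJ=\cL_W$.
\end{proof}

\subsection{Functoriality}

An isomorphism $\Phi$ as in Proposition \ref{prop:hormander} induces $\Phi^*\colon\cQ_{W'}\to\cQ_W$. The resulting map $M_{W'}\to M_W$ commutes with $z_j$, and hence with $T$. Indeed, $\Phi$ changes $\partial_{\eta_j}$ by a vector field $v$ along $U$, and $\hbar\,\mathrm{Lie}_v+v(W)=[Q,\iota_v]$ acts by zero on cohomology.

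\begin{lm}\label{lm:rigid}
Let $\Phi$ be an automorphism of $\widehat U_R$ over $R$ which preserves $W$ and is the identity on $\Lambda_W$. Then $\Phi^*$ acts on $M_W$ by the locally constant function $\det(\d_x\Phi)|_{\Lambda_W}$.
\end{lm}
\begin{proof}
For a closed point $o\in Y$ define $M_o$ like $M_W$, with $\hO$ replaced by the completed local ring at $o$. Since the $\partial_iW$ form a regular sequence, $M_o$ is $\hbar$-adically complete and has no $\hbar$-torsion, and $M_o/\hbar$ is the completion of $\cL_W$ at $o$. The map $M_W(Y)\to\prod_oM_o$ is injective modulo $\hbar$, and hence injective. So it suffices to show that $\Phi^*$ acts on each $M_o$ by a complex number. Its value can then be read off modulo $\hbar$.

The map $(\eta,\partial_\eta W)\colon\Lambda_W\to\bA^{2m}$ is an immersion at $o$, because $w|_Y$ is unramified. It is Lagrangian, because $\partial_\eta W\cdot\d\eta=\d W$ on $\Lambda_W$. Choose affine linear symplectic coordinates $(q,p)$, centered at the image of $o$, such that $q_1,\dots,q_m$ are formal coordinates on $\Lambda_W$ at $o$. The same combinations of $1,\eta_j,z_j$ are operators on $M_o$, with $[q_i,q_j]=0$ and $[p_i,q_j]=\hbar\delta_{ij}$.

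Give $x-x(o)$ and $\eta$ weight $1$, and give $\hbar$ weight $2$. The $q_j$ raise the weight, so $\C\ps{q,\hbar}$ acts on $M_o$. This module is free of rank one, since that is true modulo $\hbar$. The continuous map $\Phi^*$ commutes with $q$ and $\hbar$, so it is multiplication by a series $c(q,\hbar)$. Commutation with the $p_i$ gives $\partial_{q_i}c=0$. Commutation with $T$ then gives $\partial_\hbar c=0$.
\end{proof}

Given an equivalence $\xi_W\simeq\xi_{W'}$, the lemma shows that the locally defined maps $\varepsilon(\Phi)\Phi^*$ do not depend on the choice of $\Phi$. So they glue to an isomorphism
\[g^*\colon M_{W'}\longrightarrow M_W,\]
which commutes with $\hbar,\eta,T$ and reduces modulo $\hbar$ to the natural isomorphism between $\cL_{W'}$ and $\cL_W$. It depends only on the homotopy class of the equivalence. By construction it is compatible with composition and with \'etale restriction. It is also compatible with setting some of the $\eta_j$ to zero, provided that $W$ remains an unfolding.

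\subsection{Invariance of the filtration}

\begin{prop}\label{prop:invariance}
The isomorphism $g^*$ preserves $V$, and $\gr_Vg^*$ is the canonical isomorphism $\cP^{w'}\cong\cP^w$.
\end{prop}
\begin{proof}
The statement is local, so we may assume $g^*=\varepsilon(\Phi)\Phi^*$. Fix $\beta$. It is enough to prove both assertions in degrees less than $\beta$. By Lemma \ref{lm:topology} there is $k\geq1$ such that $I^k\cQ_W\subset V^\beta\cQ_W$ and $I^k$ is contained in the ideal of $Y$.

The restriction $\Phi_0$ of $\Phi$ to $\eta=0$ satisfies $f'\circ\Phi_0=f$. Apply Artin approximation for henselian pairs \cite[Tag 0AH5]{Sta}. After replacing $U$ by an \'etale neighborhood of $Y$, we obtain a morphism $\Psi\colon U\to U'$ with $f'\circ\Psi=f$ and $\Psi\equiv\Phi_0$ modulo $I^{k+1}$. It is \'etale near $Y$, it is the identity on $Y$, and $\varepsilon(\Psi)=\varepsilon(\Phi)$. The map $\varepsilon(\Psi)\Psi^*$ identifies the $V$-filtrations. By Section \ref{sect:perverse} it induces the canonical identification of the two models of $\cP$.

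Pulling $W'$ back along $\Psi$, we are reduced to the case where $(U',f')=(U,f)$, the sign is $1$, and
\[\Phi(x)=x+v+v_0,\qquad v\in(\eta),\quad v_0\in I^{k+1}.\]
Modulo $V^\beta$ the map $\Phi^*$ is the pullback along $x\mapsto x+v$. Write $f(x+v)-f(x)=\eta\cdot u+O(\eta^2)$. The equation $W'\circ\Phi=W$ gives $u\equiv w-w'$ modulo $I^{k}$.

Extend $V$ to $\widehat G[\hbar^{-1}]\ps{\eta}$ by giving $\hbar$ and $\eta$ degree $1$. This induces the original filtration on $\widehat G\ps{\eta}$, since $\hbar$ is injective on $\gr_VG$. For $h\in\widehat G$, Taylor's formula applied to $he^{f/\hbar}$ gives
\[h(x+v)=\exp\Bigl(-\frac{f(x+v)-f(x)}{\hbar}\Bigr)\sum_\gamma\frac{v^\gamma}{\gamma!}\,(\hbar^{-1}\nabla)^\gamma h.\]
The coefficient of each monomial in $\eta$ is a finite sum. The operators $\hbar^{-1}\nabla_i$ preserve $V$, so the terms with $\gamma\neq0$ raise $V$ by at least one. The exponential preserves $V$, and its leading term is $\exp(-\eta\cdot u/\hbar)$. Finally, $\d x_i$ pulls back to $\d x_i+O(\eta)$.

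Hence $\Phi^*$ preserves $V^\alpha$ for $\alpha\leq\beta$, and for $\alpha<\beta$ it acts on $\gr^\alpha_V$ by $\exp(-\eta\cdot u/\hbar)$. As $I^k$ kills $\gr^\alpha_V$, this is the canonical isomorphism \eqref{eq:exp}.
\end{proof}

\section{Degeneration}
\label{sect:degeneration}

\subsection{The global complex}

The following statement contains Theorem \ref{thm:B}.

\begin{thm}\label{thm:global}
There is a complex $\cC$ of sheaves of $\C\ps{\hbar}$-modules on $X$, with a decreasing filtration $V$ indexed by $\frac1e\Z$ and an operator $T$ satisfying $[T,\hbar]=\hbar^2$, which has the following properties.
\begin{enumerate}
\item The operators $\hbar$ and $T$ raise $V$ by one, $V^{-N}\cC=\cC$, and $\R\lim_\alpha\R\Gamma(X,V^\alpha\cC)=0$.
\item The restriction of $\cC$ to $X_0$ is the twisted de Rham complex $(\Omega^\bullet_{\widehat U}\ps{\hbar},\hbar\d+\d f\wedge(-))[N]$.
\item $\gr_V\cC\simeq\DR_\hbar(\cP)$, and $T$ acts in degree $\alpha$ as $\hbar(\alpha+\nu)$.
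\item $\cC/\hbar\simeq\cL$. The induced filtration on $\cL$ is a finite filtration by $\cO_\sfX$-modules, with associated graded $\bigoplus_p\iota_*\gr^F_p\DR(\cP)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take the unfoldings of Proposition \ref{prop:system} and put $\cC_n=\Kos(M_{W_n})$. Give the Koszul generators $\epsilon_j$ the $V$-degree $1$, and extend $T$ by $[T,\epsilon_j]=\hbar\epsilon_j$. Then $T$ commutes with the differential. For $\sigma\colon[k]\to[n]$ consider
\[M_{W_n}\longrightarrow M_{W_n}\otimes_{R_n}R_k=M_{W_n|_{R_k}}\cong M_{W_k}|_{X_n},\]
where the isomorphism is induced by the equivalence of Proposition \ref{prop:system}. These maps commute with $T$ and are strictly compatible with composition. Sending the superfluous $\epsilon_j$ to zero, we obtain maps $\cC_n\to\cC_k|_{X_n}$.

By Propositions \ref{prop:gr} and \ref{prop:invariance} these maps are filtered, and the associated graded diagram is the one which defines $\DR_\hbar(\cP)$. By completeness they are filtered quasi-isomorphisms. So the $\cC_n$ descend to an object $\cC$ of the filtered derived $\infty$-category of sheaves of $\C\ps{\hbar}\langle T\rangle$-modules, and (3) holds.

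We have $\R\Gamma(X_n,V^\alpha\cC)\simeq V^\alpha\cC_n(X_n)$, and $\R\Gamma(X,V^\alpha\cC)$ is the limit of these complexes over $n$. As limits commute, (1) follows. The quasi-isomorphisms $\Kos(M_{W_0})\leftarrow\Kos(\cQ_{W_0})\to\cQ_{W_0}/(\eta)$ give (2).

For (4), note that $\Kos(R_n)$ is a free resolution of $\C$ which is functorial in $[n]$. So the dg algebras $\Kos(\cO_{\Lambda_{W_n}})$, with their modules $\cC_n/\hbar=\Kos(\cL_{W_n})$, form the diagram of derived closed fibers of our system of deformations and of their square roots. By the definition of $\Def$ this diagram is $(\cO_\sfX,\cL)|_{X_\bullet}$ with its canonical descent datum. Hence $\cC/\hbar\simeq\cL$.

Since $\hbar$ is injective on $\gr_V\cC_n$, the quotient filtration on $\cC_n/\hbar$ is complete, with associated graded $\Kos(\cP^{w_n}/\hbar)$. Its steps are dg modules over $\Kos(\cO_{\Lambda_{W_n}})$, because the terms of $V^\alpha\cQ_{W_n}$ are $\hO\ps{\eta}$-modules. So they descend to $\cO_\sfX$-modules. The elements $\eta_j$ and $\epsilon_j$ raise $V$. Therefore the action on each graded piece factors through $\cO_{X_n}$, and it is the usual action on $\gr^F\DR(\cP)$. Only finitely many graded pieces have cohomology, so by completeness the steps are acyclic for large $\alpha$.
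\end{proof}

\subsection{Cohomology}

\begin{thm}\label{thm:free}
For every $i$ there is an isomorphism $\rH^i(X,\cC)[\hbar^{-1}]\cong\rH^i(X,P_\sfX)\ls{\hbar}$. If $X$ is proper, then $\rH^i(X,\cC)$ is a free $\C\ps{\hbar}$-module of finite rank, and $\gr_V\rH^i(X,\cC)\cong\rH^i(X,\DR_\hbar(\cP))$.
\end{thm}
\begin{proof}
Suppose first that $X$ is proper. The spectral sequence of the filtration $V$ on $\R\Gamma(X,\cC)$ starts with
\[E=\bigoplus_\alpha E^\alpha=\rH^\bullet(X,\DR_\hbar(\cP)),\]
which has no $\hbar$-torsion by Proposition \ref{prop:strict}. Suppose some differential is nonzero, and take the first one. It consists of maps $d\colon E^\alpha\to E^{\alpha+r}$, with $r>0$, which commute with $\hbar$ and $T$. The operator $\hbar^{-1}T$ preserves the grading of $E[\hbar^{-1}]$ and acts in degree $\alpha$ as $\alpha+\nu$, with $\nu$ nilpotent. So $d$ intertwines two operators with different generalized eigenvalues, and it must vanish on $E[\hbar^{-1}]$. Since $E\subset E[\hbar^{-1}]$, this is a contradiction.

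Thus the spectral sequence degenerates. The transition maps between the groups $\rH^i(X,\cC/V^\alpha\cC)$ are then surjective, and by Theorem \ref{thm:global}(1) their limit is $\rH^i(X,\cC)$. So this module is complete, with associated graded $\rH^i(X,\DR_\hbar(\cP))$. The latter is free over $\C[\hbar]$ of rank $\dim\rH^i(X,P_\sfX)$. Lifts of a homogeneous basis form a $\C\ps{\hbar}$-basis of $\rH^i(X,\cC)$.

For general $X$ choose $\beta$ such that $\hbar\colon\gr^\alpha_V\cC\to\gr^{\alpha+1}_V\cC$ is a quasi-isomorphism for all $\alpha\geq\beta$. Then $\bigoplus_{\alpha\geq\beta}\rH^i(X,\gr_V^\alpha\cC)$ is free over $\C[\hbar]$ of rank $\dim\rH^i(X,P_\sfX)$, and the same argument applies to $V^\beta\cC$. It remains to note that $\cC/V^\beta\cC$ is killed by a power of $\hbar$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A proper Deligne--Mumford stack has finite diagonal, so the results above apply. Multiplication by $\hbar$ is injective on $\rH^\bullet(X,\cC)$, and $\cC/\hbar\simeq\cL$. Hence $\rH^i(\sfX,\cL)=\rH^i(X,\cC)/\hbar$. The quotient filtration has associated graded $\rH^i(X,\DR_\hbar(\cP))/\hbar$, which is $\gr^F\rH^i(X,P_\sfX)$ by Proposition \ref{prop:strict}.
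\end{proof}

\begin{remark}
The proof does not use the comparison theorems of \cite{GS,Pri25}. We have not shown that $\cC$ is independent of the unfoldings or that it agrees with Pridham's quantization. Neither statement is needed below.
\end{remark}

\section{Examples}
\label{sect:examples}

\subsection{The canonical BV quantization}

Let $\cL_\hbar$ be Pridham's self-dual quantization of $\cL$ \cite{Pri19,Pri25}, viewed as a complex of sheaves on $X^{\mathrm{an}}$. It is $\hbar$-adically complete, with $\cL_\hbar/\hbar\simeq\cL^{\mathrm{an}}$. The comparison theorem of \cite{Pri25} gives $\cL_\hbar[\hbar^{-1}]\simeq P_\sfX\otimes_\C\C\ls{\hbar}$.

\begin{cor}
If $X$ is proper, then $\rH^i(X^{\mathrm{an}},\cL_\hbar)$ is free over $\C\ps{\hbar}$. If $X$ is a projective scheme and $\cE$ is a unitary local system, then $\rH^i(X^{\mathrm{an}},\cL_\hbar\otimes\cE)$ is free as well, and
\[\dim\rH^i(X^{\mathrm{an}},\cL^{\mathrm{an}}\otimes\cE)=\dim\rH^i(X,P_\sfX\otimes\cE).\]
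\end{cor}
\begin{proof}
The complex $\R\Gamma(X^{\mathrm{an}},\cL_\hbar\otimes\cE)$ is complete and its reduction has finite-dimensional cohomology, so it is perfect over $\C\ps{\hbar}$. By compactness its generic fiber is $\R\Gamma(X,P_\sfX\otimes\cE)\ls{\hbar}$. So the inequality $\geq$ holds in the displayed formula, and the cohomology is free if equality holds for all $i$. For trivial $\cE$ equality follows from Theorem \ref{thm:A} and GAGA.

In the second case Theorem \ref{thm:B} bounds the left side by $\sum_p\dim\rH^i(X^{\mathrm{an}},\gr^F_p\DR(\cP)\otimes\cE)$. The local system $\cE\oplus\overline\cE$ comes from a polarized real variation of Hodge structure of type $(0,0)$. Its tensor product with $\cP$ is a graded polarizable real mixed Hodge module. So Saito's strictness theorem applies to it, and hence to the summand $\cP\otimes\cE$. The bound therefore equals the right side.
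\end{proof}

\subsection{Lagrangian intersections}

\begin{cor}
Let $S$ be a smooth algebraic symplectic variety of dimension $2n$. Let $L_0,L_1\subset S$ be smooth closed Lagrangians with square roots of their canonical bundles, and suppose $L_0\cap L_1$ is proper over $\C$. Then
\[\dim\Ext^{n+i}_S\bigl(K_{L_0}^{1/2},K_{L_1}^{1/2}\bigr)=\dim\rH^i(L_0\cap L_1,P_{L_0\times_SL_1}).\]
\end{cor}
\begin{proof}
The derived intersection $\sfX=L_0\times_SL_1$ is $(-1)$-shifted symplectic \cite{PTVV}, and it is oriented by $\cL=K_{L_0}^{1/2}\boxtimes K_{L_1}^{1/2}$. The normal bundle of $L_0$ has determinant $K_{L_0}$, so the derived dual of $K_{L_0}^{1/2}$ on $S$ is $K_{L_0}^{1/2}[-n]$. Hence $\R\mathrm{Hom}_S(K_{L_0}^{1/2},K_{L_1}^{1/2})\simeq\R\Gamma(\sfX,\cL)[-n]$, and Theorem \ref{thm:A} applies.
\end{proof}

\subsection{Donaldson--Thomas theory}

For an oriented $(-1)$-shifted symplectic moduli scheme of sheaves on a Calabi--Yau threefold, the class of $\cL$ in the Grothendieck group $G_0(X)$ of coherent sheaves is the twisted virtual structure sheaf of \cite{NO}. If $X$ is proper, Theorem \ref{thm:A} identifies the cohomology of $\cL$ with the categorified Donaldson--Thomas invariant. The next statement holds for every $(\sfX,\cL)$ as in Theorem \ref{thm:B}.

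\begin{cor}
We have $[\cL]=\sum_p[\gr^F_p\DR(\cP)]$ in $G_0(X)$. If $X$ is a projective scheme and $A$ is a line bundle on $\sfX$ which is ample on $X$, then
\[\rH^i(\sfX,\cL\otimes A)=0\ \text{ for }i>0,\qquad\rH^i(\sfX,\cL\otimes A^{-1})=0\ \text{ for }i<0.\]
\end{cor}
\begin{proof}
Both claims follow from Theorem \ref{thm:B}. For the second we use Saito's vanishing theorem \cite[Proposition 2.33]{Sai90}, which gives the same two vanishing statements for each $\gr^F_p\DR(\cP)$ in place of $\cL$.
\end{proof}

\subsection{Necessity of the hypotheses}

Properness cannot be dropped from Theorem \ref{thm:A}: for $\sfX=\T^*[-1]\bA^1$ the space $\rH^0(\sfX,\cL)=\Omega^1(\bA^1)$ is infinite-dimensional. Nor can one drop the finiteness of stabilizers.

\begin{prop}
Let $\sfX=\T^*[-1]\mathrm{B}\mathbf{G}_m$ with its canonical orientation. No $\hbar$-adically complete deformation of $\R\Gamma(\sfX,\cL)$ becomes quasi-isomorphic to a shift of $\R\Gamma(X,P_\sfX)\ls{\hbar}$ after inverting $\hbar$. In particular, the conclusions of Theorem \ref{thm:A} and of \cite[Conjecture 1.18]{SW} fail for $\sfX$.
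\end{prop}
\begin{proof}
The tangent complex of $\mathrm{B}\mathbf{G}_m$ is $\cO[1]$, and $\cL$ is trivial. So $\R\Gamma(\sfX,\cL)=\C[u]$ with $|u|=-2$. This complex has no cohomology in positive degrees, and the same is true of any complete deformation. On the other hand $P_\sfX=\C_{\mathrm{B}\mathbf{G}_m}[-1]$, whose cohomology is nonzero in every positive odd degree.
\end{proof}

A version of Theorem \ref{thm:A} for Artin stacks with a proper good moduli space would thus have to modify one of the two cohomology theories. We leave this open.

\end{document}
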